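\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{invariant}[theorem]{Invariant}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Dm}{\Delta_{\max}}

\title{Simple Deterministic Dynamic Edge Colouring\\ in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Christiansen [SODA'26] proved that a $(1+\eps)\Delta$-edge-colouring of an $n$-vertex graph can be maintained deterministically under edge insertions and deletions in $2^{\tilde O_{\log\eps^{-1}}(\sqrt{\log n})}$ amortised time. We give a short, self-contained proof of this theorem. The proof also lowers the update time to $\poly(\log n,\eps^{-1})$, with no restriction on $\Delta$ or $\eps$.

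There are two ingredients. A single local search on a hypercube splits the graph into subgraphs of polylogarithmic degree. Each subgraph is then coloured by multi-step Vizing chains, which are steered by $O(\log n)$ lazily updated sets of vertices. The only data structure needed is the balanced search tree.
\end{abstract}

\section{Introduction \& Related Work}

A \emph{proper $k$-edge-colouring} of a simple graph assigns colours from $\{1,\dots,k\}$ to the edges so that edges with a common endpoint get different colours. If the maximum degree is $\Delta$, then $\Delta$ colours are necessary, and $\Delta+1$ suffice by Vizing's theorem~\cite{Viz}. In the dynamic problem, edges are inserted and deleted one at a time, and the colouring has to be repaired quickly after each update.

With $(1+\eps)\Delta$ colours, randomised algorithms are very fast. Duan, He, and Zhang~\cite{DHZ} reached $\poly(\log n,\eps^{-1})$ update time for large $\Delta$, and Christiansen~\cite{Chr23} did so for all $\Delta$. Bhattacharya, Costa, Panski, and Solomon~\cite{BCPS} reached $\poly(\eps^{-1})$ expected time against an oblivious adversary for large $\Delta$. Ghaffari and Peng~\cite{GhP} recently showed that $\Delta=\tilde\Omega(\eps^{-2})$ is enough for this.

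Deterministically, Bhattacharya, Chakrabarty, Henzinger, and Nanongkai~\cite{BCHN} maintain $2\Delta-1$ colours in $O(\log\Delta)$ time. For $(1+\eps)\Delta$ colours, the only subpolynomial bound we know of is the main theorem of Christiansen~\cite{Chr26}: amortised update time $2^{\tilde O_{\log\eps^{-1}}(\sqrt{\log n})}$, where the notation hides factors of $\log\log n$ and $\log\eps^{-1}$. This paper gives a much shorter proof, with a better bound.

\begin{theorem}[Informal]
Randomisation is not needed to maintain a $(1+\eps)\Delta$-edge-colouring in $\poly(\log n,\eps^{-1})$ amortised time.
\end{theorem}

\subsection{Main technical challenges}

Like the proof in~\cite{Chr26}, ours first splits the graph into subgraphs of small degree and then colours those. Each part presents an obstacle.

The splitter of~\cite{Chr26} partitions the edges into $t$ classes in time polynomial in $t$, using estimates that are refreshed in round-robin order. As $t$ must be close to $\Delta$, splitters are stacked in a hierarchy of depth $O(\sqrt{\log n})$, and their recourse multiplies from level to level. Our splitter depends only polylogarithmically on $t$. It needs neither the hierarchy nor the estimates.

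For small degrees, one must find a short augmenting chain that does not run into itself. In~\cite{Chr26} this is done by storing, for each starting point, a family of candidate chains that branch sufficiently often. Such families are shown to exist through a two-player game, and they are maintained by a splicing procedure supported by top trees. We store no candidate chains. The chain is built greedily, and each step is justified by one counting inequality.

\subsection{Further Related Work}

Haeupler, Mitrovi\'c, Ramachandran, Sheu, and Tarjan~\cite{HMRST} use a dynamic Lov\'asz Local Lemma to obtain a randomised algorithm against adaptive adversaries, with update time $(\Delta\log n)^{O(\log\eps^{-1})}$. Sadeh and Kaplan~\cite{SK} give deterministic polynomial-time algorithms with optimal recourse for large palettes. The sources of the techniques we use are listed in Section~\ref{sec:overview}.

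\subsection{Results}

Throughout, the graph is simple, has $n\ge2$ vertices, and initially has no edges. We write $\Delta$ for its \emph{current} maximum degree.

\begin{theorem}\label{thm:main}
For every $0<\eps<1$ there is a deterministic algorithm that maintains a proper edge-colouring of a dynamic graph with at most $\max\{\Delta+1,(1+\eps)\Delta\}$ colours in $\poly(\log n,\eps^{-1})$ amortised update time.
\end{theorem}

The term $\Delta+1$ matters only when $\eps\Delta<1$. There it is unavoidable, and it corresponds to rounding $(1+\eps)\Delta$ up, as is done in~\cite{Chr26}. Since $\poly(\log n,\eps^{-1})=2^{O(\log\log n+\log\eps^{-1})}$, Theorem~\ref{thm:main} implies the main theorem of~\cite{Chr26}. The output convention is also the same. Given a fixed bound on the degree, the algorithm stores one colouring explicitly. Without such a bound, it stores several and points to the one currently in force. In either case the colour of an edge is read in $O(\log n)$ time.

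The two components are as follows. In both, $\Dm\ge1$ is a given integer that bounds the maximum degree at all times.

\begin{theorem}\label{thm:split}
Let $t$ be a power of two with $t\le\Dm\le n$, and let $\lambda=\Dm/t$. One can deterministically maintain a partition of the edges into $t$ classes, each of maximum degree at most $\lambda+8\sqrt{\lambda\log^3n}$. The amortised update time is $O(\lambda^2\log^3n)$, and the amortised number of edges that change class is at most $2\lambda$.
\end{theorem}

\begin{theorem}\label{thm:low}
One can deterministically maintain a proper $(\Dm+1)$-edge-colouring in $\poly(\Dm,\log n)$ amortised update time.
\end{theorem}

The exponents in Theorems~\ref{thm:main} and~\ref{thm:low} are large, and we have not optimised them. The low-degree algorithm of~\cite{Chr26} has a worst-case bound of $(\Dm+1)^{\tilde O(\sqrt{\log n})}$. Ours is amortised, which is all that the main theorem requires.

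\section{Informal Overview}\label{sec:overview}

\subsection{The overall approach}

We apply Theorem~\ref{thm:split} with $\lambda=\Theta(\eps^{-2}\log^3n)$ and colour each class from its own palette by Theorem~\ref{thm:low}. This plan is that of~\cite{Chr26}, which follows the distributed algorithm of Ghaffari, Kuhn, Maus, and Uitto~\cite{GKMU}. To remove the bound $\Dm$, we run one copy of the algorithm for each scale of $\Delta$, as in~\cite{DHZ}.

\subsection{Dynamic $t$-splitters}

Suppose that an edge changes class whenever this reduces the number of edges it meets in its own class. A quadratic potential bounds the number of moves, and an expansion argument shows that a local optimum is balanced. Both arguments have counterparts in~\cite{Chr26}; see also~\cite{GS,GGKKS}. The expensive part is to compare each edge against all $t$ classes.

We arrange the classes as a hypercube, a familiar device in load balancing~\cite{Cyb}, and compare an edge only against the $\log t$ neighbouring classes. At a local optimum, neighbouring classes have nearly equal degrees at every vertex. The hypercube has diameter $\log t$, so the same is true of all classes. An edge is now affected by few counters, and a counter affects few edges, so violations can be found by direct inspection. The binary search of~\cite{BCHN} keeps the counters small while a repair is under way.

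\subsection{$(\Dm+1)$-edge-colouring of low degree graphs}

Vizing's argument colours a new edge by rotating a fan and then swapping two colours along a path. If the path is long, one can swap only a prefix, uncolour the next edge, and start again there. These multi-step Vizing chains are due to Greb\'ik and Pikhurko~\cite{GP} and Bernshteyn~\cite{Ber}, and were developed further in~\cite{Chr23,BD}. We take two facts from this work. First, the next fan can be chosen so that the next path is unaffected by the swap just made. Second, although we may consider $\ell$ places to cut a path, for $\ell$ as large as we like, each vertex is reachable in one step from only $\poly(\Dm)$ places. The idea of using the second fact to maintain guidance for a deterministic search is from~\cite{Chr26}.

Our guidance consists of sets $B_0,B_1,\dots,B_K$. The set $B_0$ contains all vertices, and $B_i$ contains the vertices that reach many vertices of $B_{i-1}$ in one step. By the second fact the sets shrink geometrically, so $B_K$ is empty for some $K=O(\log n)$. We cut the first path outside $B_K$, the second outside $B_{K-1}$, and so on, until a path is short. The same counting, applied to the vertices already touched, keeps the chain away from itself. The sets are updated lazily with two thresholds, in the manner of the decomposition of Bhattacharya, Henzinger, Nanongkai, and Tsourakakis~\cite{BHNT}.

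\subsection{Outline of the paper}

Section~\ref{sec:prelim} fixes notation and proves the fan lemma. Sections~\ref{sec:split} and~\ref{sec:low} prove Theorems~\ref{thm:split} and~\ref{thm:low}, and Section~\ref{sec:final} combines them. The proofs use no result from the works cited above.

\section{Preliminaries \& Notation}\label{sec:prelim}

We write $\log$ for the binary logarithm and $V$ for the vertex set. The set $N[x]$ consists of $x$ and its neighbours, and $N[S]=\bigcup_{x\in S}N[x]$. Sets and tables are balanced search trees holding only the entries that differ from their initial values. Thus an access takes logarithmic time, and no table needs to be initialised.

\subsection{Bichromatic paths and rays}

In the rest of this section and in Section~\ref{sec:low}, there are $q=\Dm+1$ colours, and $\ell$ is a length parameter fixed in Section~\ref{sec:low}. Colourings are proper but may leave an edge uncoloured. A colour is \emph{missing} at $v$ if no edge at $v$ has it. Every vertex misses some colour, and an endpoint of an uncoloured edge misses at least two.

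For distinct colours $\alpha$ and $\beta$, the edges with these colours form vertex-disjoint paths and cycles. If $w$ misses $\alpha$ or $\beta$, then its component is a path with $w$ as an end, possibly with no edges. We call it the \emph{$\alpha\beta$-path from $w$}. Its first $\ell$ vertices, or all of them if there are fewer, form the \emph{$\alpha\beta$-ray from $w$}. A ray is \emph{long} if it has $\ell$ vertices. Otherwise it is \emph{short}, and it is the whole path.

\begin{definition}
A \emph{configuration} $(x,w,\alpha,\beta)$ consists of a colouring whose only uncoloured edge is $xw$, a colour $\alpha$ missing at $x$, and a colour $\beta\ne\alpha$ missing at $w$. Its \emph{ray} is the $\alpha\beta$-ray from $w$.
\end{definition}

\subsection{Fans}

The next lemma combines Vizing's fan argument~\cite{Viz} with the second fan lemma of~\cite{GP,Ber}.

\begin{lemma}\label{lem:fan}
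Let $xy$ be the only uncoloured edge of a colouring $c$. Let $a$ be missing at $x$ and $b$ be missing at $y$. In $\poly(q,\ell,\log n)$ time, changing only edges at $x$, we can either complete the colouring or reach a configuration $(x,w,\alpha,\beta)$ whose ray is also the $\alpha\beta$-ray from $w$ under $c$, and such that
\begin{enumerate}
\item[(i)] $\{\alpha,\beta\}\cap\{a,b\}=\emptyset$ and the ray avoids $x$, or
\item[(ii)] $(\alpha,\beta)=(a,b)$ and $w\ne y$.
\end{enumerate}
If no colours $a,b$ are specified, we can either complete the colouring or reach a configuration whose ray avoids $x$.
\end{lemma}

\begin{proof}
For the last statement, ignore every mention of $a$ and $b$ below.

If $x$ and $y$ miss a common colour, use it. Otherwise choose a missing colour $m(v)$ at each $v\in N[x]$, with $m(x),m(y)\notin\{a,b\}$. This is possible because $x$ and $y$ each miss two colours, while $x$ does not miss $b$ and $y$ does not miss $a$.

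Let $w_0=y$. Given $w_k$, stop if $m(w_k)$ is missing at $x$, equals $b$, or equals $m(w_j)$ for some $j<k$. Otherwise let $xw_{k+1}$ be the edge of colour $m(w_k)$. The edges found in this way have distinct colours, so the vertices $w_0,w_1,\dots$ are distinct, and we stop at some $w_k$. None of $m(w_0),\dots,m(w_{k-1})$ is $a$, $b$ or $m(x)$.

To \emph{rotate to $w_s$} is to give $xw_p$ the colour $m(w_p)$ for all $p<s$ and to uncolour $xw_s$. The result is proper, $x$ misses the same colours as before, and $w_s$ still misses $m(w_s)$. We take the first of the following cases that applies.

\emph{Case 1: $m(w_k)$ is missing at $x$.} Rotate to $w_k$ and colour $xw_k$ with $m(w_k)$.

\emph{Case 2: $m(w_k)=b$.} Then $w_k\ne y$. Rotating to $w_k$ does not involve the colours $a$ and $b$, so $(x,w_k,a,b)$ satisfies (ii).

\emph{Case 3: $m(w_k)=m(w_j)$ with $j<k$.} Let $\alpha=m(x)$ and $\beta=m(w_j)$. These colours are distinct and lie outside $\{a,b\}$. If the $\alpha\beta$-ray from $w_j$ avoids $x$, rotate to $w_j$. This involves neither colour, so $(x,w_j,\alpha,\beta)$ satisfies (i).

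Otherwise $w_j$ and $x$ are the two ends of an $\alpha\beta$-path $Q$. The vertex $w_k$ also misses $\beta$, so its $\alpha\beta$-path is disjoint from $Q$. Rotate to $w_k$. The only effect on the colours $\alpha$ and $\beta$ is that $\beta$ moves from $xw_{j+1}$ to $xw_j$, and both of these edges have their endpoints on $Q$. Hence the ray from $w_k$ is unchanged and avoids $x$, and $(x,w_k,\alpha,\beta)$ satisfies (i).
\end{proof}

\section{Dynamic $t$-splitters}\label{sec:split}

In this section we prove Theorem~\ref{thm:split}. Let $t=2^h$, so that $h\le\log n$, and name the classes by the bit strings of length $h$. Two classes are \emph{adjacent} if they differ in exactly one bit. The \emph{load} $d_i(v)$ is the number of edges of class $i$ at $v$. Let $M=2\lambda+1$. The algorithm will keep every load at most $M$ at all times, and it will restore the following condition after each update.

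\begin{invariant}\label{inv:local}
If the edge $uv$ has class $i$ and $j$ is adjacent to $i$, then
\[
d_i(u)+d_i(v)-2\le d_j(u)+d_j(v).
\]
\end{invariant}

\subsection{Analysing the local condition}

\begin{lemma}\label{lem:balance}
If Invariant~\ref{inv:local} holds and all loads are at most $M$, then all loads are at most $\lambda+8\sqrt{\lambda\log^3n}$.
\end{lemma}

\begin{proof}
Fix adjacent classes $i$ and $j$, and let $g(v)=d_i(v)-d_j(v)$. The invariant gives $g(u)+g(v)\le2$ for an edge $uv$ of class $i$, and $g(u)+g(v)\ge-2$ for an edge of class $j$. For integers $s\ge1$, let
\[
V_s=\{v:|g(v)|\ge2s\},\qquad \mu_s=\sum_{v\in V_s}\max\{d_i(v),d_j(v)\}.
\]
Take $v\in V_{s+1}$ and an edge $uv$ in whichever of the two classes has the larger load at $v$. If that class is $i$, then $g(v)\ge2s+2$, so $g(u)\le-2s$. The other case is symmetric. Thus $u\in V_s$, and $uv$ lies in the class with the \emph{smaller} load at $u$. Counting these edges gives
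\[
\mu_{s+1}\le\sum_{u\in V_s}\min\{d_i(u),d_j(u)\}\le\Bigl(1-\frac{2s}{M}\Bigr)\mu_s\le e^{-2s/M}\mu_s,
\]
because at each $u\in V_s$ the larger load is at most $M$ and exceeds the smaller by at least $2s$.

Let $k=\lceil\sqrt{2M\ln n}\,\rceil$. As $\mu_1<n^2$, we get $\mu_{k+1}<n^2e^{-k(k+1)/M}\le1$, so $V_{k+1}$ is empty. Since $\lambda\ge1$ and $M\le3\lambda$, every vertex $v$ satisfies
\[
|d_i(v)-d_j(v)|\le2k+1\le8\sqrt{\lambda\log n}.
\]
At each vertex some class has load at most $\lambda$, and every class is at most $h\le\log n$ adjacencies away from that one. The lemma follows.
\end{proof}

\subsection{Dynamically maintaining Invariant~\ref{inv:local}}

For an edge $uv$ that currently has no class, the \emph{cost} of class $j$ is $d_j(u)+d_j(v)$. The costs sum to at most $2\Dm$. We find a class of cost at most $2\lambda$ as in~\cite{BCHN}. For each vertex and each bit string $p$ of length at most $h$, we store the number of incident edges whose class begins with $p$. Starting from the empty string, we repeatedly append the bit for which the sum of the counts at $u$ and $v$ is smaller. Each bit at least halves this sum, so after $h$ steps it is at most $2\Dm/t=2\lambda$. We call the result the \emph{cheap class} of $uv$.

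An inserted edge is placed in its cheap class, and a deleted edge is just removed. Then, as long as some edge violates Invariant~\ref{inv:local}, we \emph{move} it:
\begin{quote}
Take the edge out of its class $i$. Among its cheap class and the $h$ classes adjacent to $i$, place it in one of least cost.
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Every placement has cost at most $2\lambda$, so no load ever exceeds $M$. Consider the potential
\[
\Phi=\sum_{v}\sum_{i}\binom{d_i(v)}{2}.
\]
Placing an edge raises $\Phi$ by the cost of its new class. Taking an edge $uv$ out of class $i$ lowers $\Phi$ by $d_i(u)+d_i(v)-2$, where the loads are those before the removal. By the definition of a violation, a move therefore lowers $\Phi$ by at least $1$. An insertion raises $\Phi$ by at most $2\lambda$, and a deletion does not raise it. As $\Phi$ starts at $0$ and is never negative, the total number of moves is at most $2\lambda$ times the number of insertions. In particular each repair ends, and Lemma~\ref{lem:balance} then gives the degree bound.

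To find violations, we store the set of violating edges and a list of the edges of each class at each vertex. An insertion, deletion or move changes at most four loads. A change to $d_j(v)$ affects only the edges at $v$ whose class is $j$ or adjacent to $j$. There are at most $(h+1)M$ of them, and each is retested with $O(h)$ table accesses. So an insertion, deletion or move takes $O(\lambda\log^3n)$ time, which also covers the prefix counts and the search for the cheap class.
\end{proof}

\section{Deterministic Dynamic Edge-Colouring of Low-Degree Graphs}\label{sec:low}

In this section we prove Theorem~\ref{thm:low}. Recall that $q=\Dm+1$, and set
\[
K=\lfloor\log n\rfloor+1,\qquad \theta=6q^7K,\qquad \ell=6\theta .
\]

\subsection{Contents of the data structure}

The \emph{view} $\Gamma(x)$ of a vertex $x$ is the set of vertices that lie on rays starting in $N[x]$. We say that $x$ \emph{sees} these vertices. Every vertex starts some ray, so $N[x]\subseteq\Gamma(x)$. Also $|\Gamma(x)|\le q^3\ell$. For $S\subseteq V$ and $s\ge1$, let
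\[
F_s(S)=\{x\in V:|\Gamma(x)\cap S|\ge s\}.
\]

\begin{lemma}\label{lem:view}
\begin{enumerate}
\item[(a)] Each vertex is seen by at most $q^3$ vertices. Hence $|F_s(S)|\le q^3|S|/s$.
\item[(b)] Inserting, deleting or recolouring edges with no endpoint in $\Gamma(x)$ changes neither $N[x]$ nor the rays starting in $N[x]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For each of the $\binom q2$ pairs of colours, a vertex $z$ lies on at most one path, and that path has at most two ends. So the rays through $z$ have at most $q^2$ starting vertices, and each of these is in $N[x]$ for at most $q$ vertices $x$. The second claim follows by counting the pairs $(x,z)$ with $z\in\Gamma(x)\cap S$.

(b) Listing $N[x]$ and tracing its rays examines only edges at vertices of $\Gamma(x)$.
\end{proof}

Between updates all edges are coloured. For each vertex we store its view and the list of vertices that see it. We also store sets $B_1,\dots,B_K\subseteq V$ that satisfy the following condition, where $B_0=V$.

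\begin{invariant}\label{inv:layers}
For $1\le i\le K$, we have $F_{2\theta}(B_{i-1})\subseteq B_i\subseteq F_{\theta}(B_{i-1})$.
\end{invariant}

Initially $\Gamma(x)=\{x\}$ for all $x$, and $B_1,\dots,B_K$ are empty. By Lemma~\ref{lem:view}(a), the invariant gives $|B_i|\le|B_{i-1}|/2$. As $2^K>n$, we always have $B_K=\emptyset$.

\subsection{Colouring a new edge}\label{sec:insert}

While a new edge is being coloured, the data structure is frozen: \emph{in this subsection, $\Gamma$, $F_s$ and $B_i$ refer to the graph and the colouring before the insertion.} Rays and neighbourhoods refer to the current ones. We let $T$ be the set of endpoints of the edges that have so far been inserted, coloured or uncoloured during this update. In particular, $T$ contains both ends of the uncoloured edge.

Let $(x,w,\alpha,\beta)$ be a configuration whose ray $R=(v_1,v_2,\dots)$ avoids $x$. Here $v_1=w$.

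If $R$ is short, we \emph{finish}: we swap $\alpha$ and $\beta$ on $R$, and colour $xw$ with $\alpha$. After the swap both $x$ and $w$ miss $\alpha$, so this completes the colouring.

If $R$ is long, then for any $r<\ell$ we can take a \emph{step at $v_r$}, which has two parts.
\begin{enumerate}
\item \emph{Shift.} Let $b$ be the colour of $v_rv_{r+1}$, and let $a$ be the other colour in $\{\alpha,\beta\}$. Uncolour $v_rv_{r+1}$, swap $\alpha$ and $\beta$ on the path $v_1\dots v_r$, and colour $xw$ with $\alpha$. The colouring is again proper, $v_r$ misses $a$, and $v_{r+1}$ misses $b$.
\item \emph{Fan.} Apply Lemma~\ref{lem:fan} with $(v_r,v_{r+1})$ in the role of $(x,y)$ and with the colours $a,b$.
\end{enumerate}
A step either completes the colouring or produces a new configuration. It adds to $T$ only vertices of $N[R]$, of which there are at most $q\ell$.

\begin{definition}
For $0\le i\le K$, a configuration $(x,w,\alpha,\beta)$ with ray $R$ is \emph{$i$-good} if
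\[
x\notin R,\qquad |R\cap B_i|<2\theta,\qquad |R\cap F_1(T)|<2\theta,\qquad |T|\le(K+1-i)q\ell .
\]
\end{definition}

The second condition measures progress. The third says that from most places on $R$, no ray leads back to the part of the graph that has already been changed.

\begin{lemma}\label{lem:step}
If an $i$-good configuration has a long ray, then $i\ge1$, and some step either completes the colouring or produces an $(i-1)$-good configuration.
\end{lemma}

\begin{proof}
Let $(x,w,\alpha,\beta)$ be the configuration, $c$ its colouring and $R$ its ray. Since $|R\cap B_0|=\ell>2\theta$, we have $i\ge1$. Let $P$ be the whole $\alpha\beta$-path from $w$, and let $z$ be its other end. Put $T^+=T\cup N[R]$, so that
\[
|T^+|\le(K+2-i)q\ell\le2Kq\ell .
\]
Two applications of Lemma~\ref{lem:view}(a) give
\[
|F_{2\theta}(F_1(T^+))|\le\frac{q^6\cdot2Kq\ell}{2\theta}=6q^7K=\theta .
\]
Hence fewer than $2\theta+2\theta+\theta+q+1\le\ell$ vertices of $R$ belong to
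\begin{equation}\label{eq:bad}
B_i\ \cup\ F_1(T)\ \cup\ F_{2\theta}(F_1(T^+))\ \cup\ N[z]\ \cup\ \{v_\ell\}.
\end{equation}
Choose a vertex $x'=v_r$ of $R$ outside this set, let $y'=v_{r+1}$, and step at $x'$. Let $c'$ be the colouring after the shift. Suppose that the fan does not complete the colouring, and let $(x',w',\alpha',\beta')$ be the new configuration. By Lemma~\ref{lem:fan}, its ray $R'$ is the $\alpha'\beta'$-ray from $w'$ under $c'$. We claim that
\begin{equation}\label{eq:claim}
R'\subseteq\Gamma(x')\qquad\text{and}\qquad x'\notin R'.
\end{equation}

Since $x'\notin F_1(T)$, the view $\Gamma(x')$ is disjoint from $T$. By Lemma~\ref{lem:view}(b), the rays of $c$ starting in $N[x']$ are the same as before the insertion. They therefore lie in $\Gamma(x')$ and avoid $T$. As $w'\in N[x']$, it is enough to show that $R'$ is a ray of $c$ that avoids $x'$. We consider the two outcomes of Lemma~\ref{lem:fan}.

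In outcome (i), $R'$ avoids $x'$, and the shift did not involve the colours $\alpha'$ and $\beta'$. So $R'$ is also a ray of $c$.

In outcome (ii), we have $\{\alpha',\beta'\}=\{\alpha,\beta\}$ and $w'\notin\{x',y'\}$, and $w'$ misses $\alpha$ or $\beta$ under $c'$. The interior vertices of $P$ other than $x'$ and $y'$ have both colours under $c'$, so $w'$ is not one of them. Also $w'\notin\{x,w\}$, because $x,w\in T$, and $w'\ne z$, because $x'\notin N[z]$. Thus $w'\notin P\cup\{x\}$. The shift changed only edges with both endpoints in $P\cup\{x\}$, so $w'$ starts an $\alpha\beta$-ray under $c$ as well. That ray avoids $P$, which is a different component, and it avoids $x\in T$. It is therefore unaffected by the shift, and so equals $R'$. It avoids $x'$ because $x'\in P$. This proves~\eqref{eq:claim}.

It remains to check the last three conditions of $(i-1)$-goodness. Let $T'\subseteq T^+$ be the value of $T$ after the step, so that $|T'|\le(K+2-i)q\ell$. By Invariant~\ref{inv:layers}, $x'\notin B_i$ implies $x'\notin F_{2\theta}(B_{i-1})$. We also chose $x'\notin F_{2\theta}(F_1(T^+))$. With~\eqref{eq:claim} this gives
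\[
|R'\cap B_{i-1}|\le|\Gamma(x')\cap B_{i-1}|<2\theta,\qquad
|R'\cap F_1(T')|\le|\Gamma(x')\cap F_1(T^+)|<2\theta .\qedhere
\]
\end{proof}

\paragraph{The insertion algorithm.}
Apply Lemma~\ref{lem:fan} to the new edge, with no colours specified. If this does not complete the colouring, the resulting configuration is $K$-good: its ray avoids $x$, and we have $B_K=\emptyset$, $|T|\le q$ and $|F_1(T)|\le q^4<2\theta$.

Now suppose that the current configuration is $i$-good. If its ray is short, finish. Otherwise try the steps at $v_1,\dots,v_{\ell-1}$ in turn, and keep the first one that completes the colouring or produces an $(i-1)$-good configuration. Each unsuccessful step is undone, together with its additions to $T$. The algorithm does not need to compute $z$ or the set~\eqref{eq:bad}.

By Lemma~\ref{lem:step}, the colouring is complete after at most $K$ kept steps. Hence at most $K\ell$ steps are tried, and $|T|=O(Kq\ell)$ throughout. Goodness is tested by tracing one ray and reading $F_1(T)$ from the stored lists. The insertion therefore takes $\poly(q,\log n)$ time.

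\subsection{Maintaining the data structure}

After an insertion, let $T$ be the final set from Section~\ref{sec:insert}. A deletion needs no recolouring, and in that case we let $T$ consist of the two endpoints. By Lemma~\ref{lem:view}(b), only the vertices that saw a vertex of $T$ before the update can have a different view now. We \emph{refresh} each of them by recomputing its view and adjusting the stored lists.

Then, for $i=1,\dots,K$ in this order, we \emph{inspect} every vertex $x$ that has just been refreshed or that sees a vertex which has just entered or left $B_{i-1}$. If $|\Gamma(x)\cap B_{i-1}|\ge2\theta$, we put $x$ in $B_i$. If $|\Gamma(x)\cap B_{i-1}|<\theta$, we take $x$ out of $B_i$. Otherwise we do nothing. For the vertices not inspected, $\Gamma(x)\cap B_{i-1}$ has not changed, so this restores Invariant~\ref{inv:layers}.

\begin{lemma}\label{lem:amort}
If a sequence of updates causes $\rho$ refreshes in total, then it causes $O(Kq^3\rho)$ inspections.
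\end{lemma}

\begin{proof}
A \emph{change} to $B_i$ is the entry or departure of one vertex. Let $C_i$ be the total number of changes to $B_i$, so that $C_0=0$.

Consider a change to $B_i$ at a vertex $x$. Its \emph{period} consists of the updates after the previous change to $B_i$ at $x$, or from the start if there was none, up to and including the present update. If $x$ is refreshed in this period, charge $1$ to such a refresh. Otherwise $\Gamma(x)$ is fixed during the period, and $|\Gamma(x)\cap B_{i-1}|$ has gone from below $\theta$ to at least $2\theta$, or the reverse. (At the start it is at most $1$.) So at least $\theta$ changes to $B_{i-1}$ occurred inside $\Gamma(x)$ during the period, and we charge $1/\theta$ to each of them.

For fixed $i$ and $x$, the periods are disjoint. Hence a refresh is charged at most $1$, and by Lemma~\ref{lem:view}(a) a change to $B_{i-1}$ is charged at most $q^3/\theta\le1/2$. Thus $C_i\le\rho+C_{i-1}/2$, and $C_i\le2\rho$ by induction. The number of inspections for $B_i$ is at most $\rho+q^3C_{i-1}=O(q^3\rho)$.
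\end{proof}

\subsection{The proof of Theorem~\ref{thm:low}}

Section~\ref{sec:insert} colours each new edge in $\poly(q,\log n)$ time. An update causes at most $q^3|T|=O(Kq^4\ell)$ refreshes, so by Lemma~\ref{lem:amort} it causes $\poly(q,\log n)$ inspections in the amortised sense. A view has at most $q^3\ell$ vertices, so each refresh or inspection takes $\poly(q,\log n)$ time. \qed

\section{Putting it all together}\label{sec:final}

We use the following way of postponing updates twice.

\begin{observation}\label{obs:sync}
Let $\mathcal A$ be a dynamic algorithm that requires maximum degree at most $D$, and let $H$ be any dynamic graph. Store the symmetric difference between the edges of $H$ and the edges held by $\mathcal A$. Whenever $H$ has maximum degree at most $D$, we may \emph{synchronise} $\mathcal A$ with $H$ by passing on this difference, deletions first. Then $\mathcal A$ never holds a graph of maximum degree above $D$, and it receives no more updates than $H$ does.
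\end{observation}

Indeed, each intermediate graph is a subgraph of the old graph or of the new one, and each update to $H$ adds at most one edge to the difference.

\subsection{The final algorithm}

\begin{lemma}\label{lem:fixed}
Let $0<\delta<1$, and let an integer bound $1\le\Dm\le n$ on the maximum degree be given. One can deterministically maintain a proper edge-colouring with at most $\max\{\Dm+1,(1+\delta)\Dm\}$ colours in $\poly(\log n,\delta^{-1})$ amortised update time.
\end{lemma}

\begin{proof}
Let $L=81\delta^{-2}\lceil\log n\rceil^3$. If $\Dm<L$, use Theorem~\ref{thm:low} directly. Otherwise choose a power of two $t$ such that $\lambda=\Dm/t$ lies in $[L,2L)$, and run Theorem~\ref{thm:split}. Since
\[
\lambda+8\sqrt{\lambda\log^3n}+1\le\lambda+9\sqrt{\lambda\log^3n}\le(1+\delta)\lambda,
\]
each class has maximum degree at most $D=\lfloor(1+\delta)\lambda\rfloor-1$ after each update.

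Give each class its own $D+1$ colours and its own instance of Theorem~\ref{thm:low}, created when it is first needed. Once the splitter has finished an update, synchronise the instances whose classes have changed. The combined colouring is proper and uses $t(D+1)\le(1+\delta)\Dm$ colours. The instances together receive an amortised $O(\lambda)$ updates for each update to the graph, at an amortised cost of $\poly(D,\log n)$ each. As $D$ and $\lambda$ are $O(L)$, the time bound follows.
\end{proof}

\subsection{Dynamic $\Delta$}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta=\eps/3$. Define thresholds by $D_0=0$ and
\[
D_k=\min\bigl\{n,\ \lfloor(1+\delta)(D_{k-1}+1)\rfloor\bigr\},
\]
stopping when $D_k=n$. Before that point $D_k\ge\max\{1,(1+\delta)D_{k-1}\}$, so there are $O(\delta^{-1}\log n)$ thresholds. For each $k\ge1$, keep one copy of the algorithm of Lemma~\ref{lem:fixed} with $\Dm=D_k$, and record its pending updates as in Observation~\ref{obs:sync}. The value of $\Delta$ is tracked by a search tree of the degrees.

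After an update that leaves $\Delta\ge1$, find the $k$ with $D_{k-1}<\Delta\le D_k$. Synchronise copy $k$ with the graph, and declare its colouring to be the current one. No copy receives more updates than the graph, so the amortised time is $O(\delta^{-1}\log n)\cdot\poly(\log n,\delta^{-1})=\poly(\log n,\eps^{-1})$.

Finally we count colours. Since $D_{k-1}+1\le\Delta$, we have $D_k\le(1+\delta)\Delta$. If $D_k=\Delta$, the bound is that of Lemma~\ref{lem:fixed}. Otherwise $\Delta+1\le D_k\le(1+\delta)\Delta$, so $\delta\Delta\ge1$, and hence $D_k+1\le(1+\delta)D_k$. Copy $k$ then uses at most
\[
(1+\delta)D_k\le(1+\delta)^2\Delta\le(1+\eps)\Delta
\]
colours.
\end{proof}

\end{document}
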